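\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\renewcommand\geq{\geqslant}
\renewcommand\leq{\leqslant}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\N{\mathbb N}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\cald{\mathcal D}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title{Irrational Seshadri constants on very general blow ups\\ and the optimal number of points}
\author{Claude}
\date{Autonomous unpublished manuscript}
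\maketitle

\begin{abstract}
We show, without assuming the SHGH Conjecture, that the blow up of $\P^2$ in $s$ very general points carries an ample line bundle with irrational Seshadri constant for every $s\geq 9$. For $\P^n$ with $n\geq 5$ the same holds at a very general point if and only if $s\geq 2^n$. The latter result comes from a Nagata-type theorem with two different multiplicities, valid on every smooth complex projective variety of dimension at least two.

\medskip\noindent
\textbf{Keywords}\enspace Seshadri constants, Nagata Conjecture, SHGH Conjecture, degenerations

\smallskip\noindent
\textbf{Mathematics Subject Classification}\enspace 14C20
\end{abstract}

\section{Introduction}

Nagata's conjecture and its asymptotic version for arbitrary varieties were recently proved by OpenAI \cite{OAIa,OAIb,OAIc}. These results concern very general points of equal multiplicity. In this paper we allow a second multiplicity, and use this freedom to find out how many points must be blown up before irrational one-point Seshadri constants appear.

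We work over $\C$. For an ample line bundle $L$ on a smooth projective variety of dimension $n$, Demailly \cite{Dem} defined the Seshadri constant at a point $x$ as
\[
\eps(L;x)=\inf_{C\ni x}\frac{L\cdot C}{\mult_xC}.
\]
It never exceeds $\sqrt[n]{L^n}$. Whether it can be irrational was a long-standing question, see \cite[Remark 5.1.13]{PAG}.

Dumnicki, K\"uronya, Maclean and Szemberg \cite[Theorem 1.1]{DKMS} gave a conditional answer. If $s\geq 9$ and the Segre--Harbourne--Gimigliano--Hirschowitz (SHGH) Conjecture holds for $s$ and $s+1$ points, then some ample line bundle on the blow up of $\P^2$ in $s$ very general points has an irrational Seshadri constant at a very general point. Hanumanthu and Harbourne \cite{HH} weakened the hypothesis to a conjecture on negative curves. Laface and Ugaglia \cite{LU} settled the case $s=9$ unconditionally, and their construction was extended to an infinite series in \cite{MMSZ}. Examples on K3 surfaces and on surfaces of general type are due to Rollenske \cite{Rol}.

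Our main result removes the SHGH hypothesis for all $s\geq 9$ and extends the conclusion to higher dimensions.

\begin{theorem}\label{thm:main}
Let $n=2$ or $n\geq 5$. The blow up of $\P^n$ in $s$ very general points carries an ample line bundle whose Seshadri constant at a very general point is irrational if and only if
\begin{itemize}
\item[a)] $s\geq 9$, when $n=2$;
\item[b)] $s\geq 2^n$, when $n\geq 5$.
\end{itemize}
In these cases the constant can be chosen algebraic of degree $n$ over $\Q$.
\end{theorem}

The case $n=2$, $s=9$ is quoted from \cite{LU}, and the necessity of the bounds follows from known results. For $n=3,4$ we do not reach the optimal bound: there $s\geq 2^n$ is necessary, and we prove that $s\geq 3^n$ is sufficient.

Part b) is a special case of a statement about arbitrary varieties. From now on $X$ is a smooth projective variety of dimension $n\geq 2$, $A$ is an ample and globally generated line bundle on $X$, and $w=A^n$. We set
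\[
e=\begin{cases}
4&\text{if }(n,w)=(2,1),\\
3&\text{if }(n,w)=(2,2),\,(3,1),\,(3,2),\,(4,1),\\
2&\text{otherwise.}
\end{cases}
\]
On a blow up of $X$ in distinct points we write $E_i$ for the exceptional divisors and keep the letter $A$ for the pull back.

\begin{theorem}\label{thm:nef}
Let $s,t\geq 1$ be integers and let $0<\mu\leq m\leq 1/e$ be real numbers with $sm^n+t\mu^n\leq w$. Then
\[
A-m(E_1+\dots+E_s)-\mu(E_{s+1}+\dots+E_{s+t})
\]
is nef on the blow up of $X$ in $s+t$ very general points.
\end{theorem}

\begin{corollary}\label{cor:homog}
Let $s\geq e^nw$ and let $\E=E_1+\dots+E_s$ on the blow up of $X$ in $s$ very general points. For every rational number $\delta$ with
\begin{equation}\label{eq:delta}
\sqrt[n]{\frac{w}{s+1}}\leq\delta<\sqrt[n]{\frac ws}
\end{equation}
the $\Q$-divisor $L=A-\delta\E$ is ample, and $\eps(L;x)=\sqrt[n]{L^n}$ at a very general point $x$. This number has degree $n$ over $\Q$ for a dense set of $\delta$.
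\end{corollary}

For $X=\P^2$ these are the divisors studied in \cite{DKMS}. The Corollary covers them for $s\geq 16$; Theorem \ref{thm:main} a) uses other line bundles.

The closest earlier result to Theorem \ref{thm:nef} is the case $m=\mu$, proved in \cite{OAIb,OAIc} for sufficiently many points. Ito \cite[Theorem 1.1]{Ito} shows that $3^n$ points suffice there for $\P^n$, and $2^nw$ points for other varieties. We borrow two ideas from these works. One is to pass through a chain of monomial simplices of equal volume. The other is to extract a real parameter from a curve with a node, see also Tevelev \cite{Tev} and Bruce \cite{Bru}. We add two ingredients. A curve acquiring many nodes at independent speeds supplies many such parameters at once (Lemma \ref{lem:halve}). A degree estimate then spends $n-1$ of them on the second multiplicity (Proposition \ref{prop:bound}).

\section{Irrational one point Seshadri constants and Nagata-type inequalities}

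In this section we deduce the results of the introduction from two inequalities for multiplicities of divisors. The first lemma converts such inequalities into nefness.

\begin{lemma}\label{lem:nef}
Let $P_i\in X$ be finitely many distinct points and let $m_i>0$ satisfy $\sum m_i^n=w$. Assume that for no $k\geq1$ there is a non-zero section of $kA$ with multiplicity greater than $km_i$ at every $P_i$. Then $A-\sum m_iE_i$ is nef.
\end{lemma}

\begin{proof}
Let $Z_k$ be the scheme of fat points of multiplicities $\lfloor km_i\rfloor+1$. The restriction $H^0(X,kA)\to H^0(Z_k,kA)$ is injective, and both spaces have dimension $wk^n/n!+O(k^{n-1})$. So its cokernel has dimension $O(k^{n-1})$, and the same bound holds for the restriction to any subscheme of $Z_k$. Let $M=A-\sum c_iE_i$ with rational $0<c_i<m_i$. Using Serre vanishing on $X$ we get
\[
h^i(kM)=O(k^{n-1})\qquad\text{for $i>0$ and $k$ sufficiently divisible.}
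\]
Fix a very ample divisor $B=lA-\sum E_i$. For small rational $\tau>0$, the class $M-\tau B$ is a positive multiple of a class of the same form as $M$, so it satisfies the same estimate. By \cite[Theorem A]{dFKL}, if $M$ were not ample, then for small rational $\tau>0$ some higher cohomology group of multiples of $M-\tau B$ would grow like $k^n$. Hence $M$ is ample, and we let $c_i\to m_i$.
\end{proof}

The proof of the next proposition is postponed to Section \ref{sec:deg}.

\begin{proposition}\label{prop:ineq}
Let $k$ and $b$ be positive integers.
\begin{itemize}
\item[a)] In the setting of Theorem \ref{thm:nef}, assume that $sm^n+t\mu^n=w$ and $(n,w)\neq(2,1)$. Take $s+t$ very general points of $X$. If a non-zero section of $kA$ has multiplicity at least $km$ at the first $s$ points and at least $b$ at the others, then $b\leq k\mu$.
\item[b)] Let $q\geq 2$ and take $q+9$ very general points of $\P^2$. If a curve of degree $k$ has multiplicity at least $k/3$ at the first eight points, at least $k/(3q)$ at the next $q$ points and at least $b$ at the last one, then $b\leq\frac k3\sqrt{1-1/q}$.
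\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:nef}]
If $(n,w)=(2,1)$, we replace $A,m,\mu$ by $2A,2m,2\mu$. A nef class $A-\sum m_iE_i$ stays nef when the $m_i$ are replaced by smaller non-negative numbers. We may therefore raise $\mu$ towards $m$, then raise both towards $1/e$, and finally add points of multiplicity $1/e$. Since $e^nw$ is an integer, the equality $sm^n+t\mu^n=w$ is reached at some stage. Now apply Proposition \ref{prop:ineq} a) and Lemma \ref{lem:nef}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:homog}]
We have $\sqrt[n]{w/s}\leq 1/e$, so $A-\sqrt[n]{w/s}\,\E$ is nef by Theorem \ref{thm:nef} with $m=\mu$. As $A-c\E$ is ample for small $c>0$, so is $L$. By \eqref{eq:delta} the number $\mu=\sqrt[n]{w-s\delta^n}=\sqrt[n]{L^n}$ lies in $(0,\delta]$. Theorem \ref{thm:nef} with $m=\delta$ and $t=1$ gives $\eps(L;x)\geq\mu$, hence equality.

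A non-constant integer polynomial has roots modulo infinitely many primes. Choose a prime $p\nmid nsw$ such that $w-sT^n$ has a root modulo $p$. This root is simple, so there is an integer $c$ with $\ord_p(w-sc^n)=1$. The rational numbers $\delta$ with $\ord_p(\delta-c)\geq2$ are dense in $\R$. For each of them $T^n-(w-s\delta^n)$ is irreducible by Eisenstein's criterion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $H$ be the hyperplane class. If $s+1\leq 2^n$, then the cone of curves of the blow up of $\P^n$ in $s+1$ very general points is generated by lines in the exceptional divisors and strict transforms of lines \cite[Proposition 4.1]{CLO}. Thus for $s<2^n$ an ample line bundle $dH-\sum m_iE_i$ has the integral Seshadri constant $d-\max m_i$ at a very general point. For $n=2$ and $s\leq8$ all Seshadri constants of ample line bundles are rational, see \cite[Remark 2.3]{HH}. This proves necessity.

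For $n\geq 5$ sufficiency is Corollary \ref{cor:homog} with $A=H$, after clearing denominators. For $n=3,4$ the same Corollary gives the bound $3^n$ stated in the introduction.

Let $n=2$. For $s=9$ the divisor $9H-3(E_1+\dots+E_5)-2(E_6+\dots+E_9)$ is ample, with Seshadri constant $2\sqrt5$ at a very general point \cite[Theorem 2]{LU}. For $s\geq10$ put $q=s-8$ and
\[
L=3qH-q(E_1+\dots+E_8)-(E_9+\dots+E_s),\qquad L^2=q(q-1).
\]
Then $L=\Gamma_1+\dots+\Gamma_q$, where $\Gamma_i$ is the strict transform of the smooth cubic through the points $P_1,\dots,P_8,P_{8+i}$. Each $\Gamma_i$ is nef, since $\Gamma_i^2=0$. Suppose that $L\cdot C=0$ for an irreducible curve $C$. Then $C$ is neither exceptional nor one of the $\Gamma_i$, and it is disjoint from $\Gamma_1$. This gives a relation $dH\sim\sum_{i\leq9}m_iP_i$ with $d>0$ on the first cubic, which is impossible for very general points. So $L$ is ample by the Nakai--Moishezon criterion.

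Proposition \ref{prop:ineq} b) and Lemma \ref{lem:nef} show that $\eps(L;x)=\sqrt{q(q-1)}$ at a very general point. This number is irrational for all $q\geq2$.
\end{proof}

\begin{example}
On the blow up of $\P^5$ in $32$ very general points the line bundle $L=201H-100\E$ is ample. At a very general point $\eps(L;x)=\sqrt[5]{201^5-200^5}$. This lies strictly between $95$ and $96$, so it is irrational. With $31$ points, all Seshadri constants at a very general point are integers.
\end{example}

\section{Multiplicity bounds for linear systems over the projective line}

Put $r=n-1$ and let $z,y_1,\dots,y_r$ be coordinates on $\C^n$. We view $z$ as the affine coordinate of $\P^1$. For an $\R$-divisor $G=\sum G(p)\,p$ on $\P^1$ let
\[
H^0(G)=\{f\in\C(z):\ \ord_pf\geq-G(p)\text{ for all }p\in\P^1\}.
\]
A non-zero element of $H^0(G)$ has at most $\deg G$ zeros outside the support of $G$, counted with multiplicity. Given $\R$-divisors $N_1,\dots,N_r$ of positive degree, we consider the finite-dimensional space
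\[
V(G;N_1,\dots,N_r)=\bigoplus_{\beta\in\N^r}H^0\Big(G-\sum\beta_iN_i\Big)\,y^\beta .
\]
If all $N_i$ are equal to $N$ we write $V(G;N)$, and we use this notation for any number of variables $y_i$. With no variables it means $H^0(G)$.

\begin{lemma}\label{lem:subst}
Assume that $\deg\lfloor N\rfloor\geq0$. Let $p\in\P^1$ and $j\geq0$ satisfy $N(p)+j\in\Z$, and put $N'=N+jp$. There is $g\in H^0(N')$ with the following property. If a non-zero $F\in V(G;N)$ factors as $F=(y_1-g)^\beta F'$ in $\C(z)[y]$, and $G'=G-\beta N'$, then
\[
F'\in V(G';N)\qquad\text{and}\qquad F'|_{y_1=g}\in V(G'+j\kappa p;N')
\]
for every real number $\kappa\geq\deg_yF'$. Here $\deg_y$ is the total degree in the variables $y_i$.
\end{lemma}

\begin{proof}
The divisor $\lfloor N'\rfloor$ is base point free, so we can choose $g\in H^0(N')$ with $\ord_pg=-N'(p)$. For $x\in\P^1$ consider the Gauss valuation
\[
v_x\Big(\sum f_\gamma y^\gamma\Big)=\min_\gamma\big(\ord_xf_\gamma-|\gamma|N(x)\big).
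\]
Membership in $V(G;N)$ means that $v_x\geq-G(x)$ for all $x$. By the choice of $g$ we have $v_x(y_1-g)=-N'(x)$ for all $x$. This gives the first claim.

Let $fy_1^cy^\gamma$ be a term of $F'$, where $y^\gamma$ does not involve $y_1$. For $x\neq p$ we get $\ord_x(fg^c)\geq-G'(x)+|\gamma|N'(x)$, while
\[
\ord_p(fg^c)\geq-G'(p)+|\gamma|N'(p)-j(c+|\gamma|).
\]
Since $c+|\gamma|\leq\kappa$, the second claim follows.
\end{proof}

For $0<\omega\leq1$, the \emph{$\omega$-order} of a function at $P\in\C^n$ is its weighted order of vanishing, where $z-z(P)$ has weight $1$ and each $y_i-y_i(P)$ has weight $\omega$. For $\omega=1$ this is the multiplicity.

\begin{proposition}\label{prop:bound}
Let $\omega_1,\dots,\omega_s,\lambda\in(0,1]$, let $M>0$ and let $t\geq1$ be an integer. Put
\[
\sigma=\sum\omega_i,\qquad \eta_l=t\lambda^{n-l}\quad(0\leq l\leq r),\qquad j_l=\eta_l-\eta_{l-1}\quad(1\leq l\leq r).
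\]
Let $G$ and $N$ be $\R$-divisors with $\deg N=\sigma+t\lambda^n$, $\deg G=M\deg N$ and $\deg\lfloor N\rfloor\geq0$. Assume that there are distinct points $p_1,\dots,p_r\in\P^1$ with
\begin{equation}\label{eq:congr}
N(p_l)+j_l\in\Z\qquad(1\leq l\leq r).
\end{equation}
Suppose that for all points $P_1,\dots,P_s,Q_1,\dots,Q_t\in\C^n$ with distinct $z$-coordinates outside a fixed finite set, there is a non-zero $F\in V(G;N)$ with $\omega_i$-order at least $\omega_iM$ at each $P_i$ and multiplicity at least $b$ at each $Q_i$. Then $b\leq\lambda M$.
\end{proposition}

\begin{proof}
Let $N^{(l)}=N+j_1p_1+\dots+j_lp_l$. This divisor has degree $\sigma+\eta_l$. Let $g_l$ be the function given by Lemma \ref{lem:subst} for $N^{(l-1)}$, $p_l$ and $j_l$. Choose all the points $P_i$ and $Q_i$ on the curve
\[
y_1=g_1(z),\ \dots,\ y_r=g_r(z),
\]
with general $z$-coordinates, and let $F_0=F$ be the corresponding function. For $l=1,\dots,r$ write
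\[
F_{l-1}=(y_l-g_l)^{\beta_l}F_l',\qquad F_l=F_l'|_{y_l=g_l}\neq0,
\]
and put $B_l=\beta_1+\dots+\beta_l$, $B_0=0$. The function $y_l-g_l$ has $\omega$-order exactly $\omega$ at each chosen point, and the substitution $y_l=g_l$ does not lower $\omega$-orders. Hence $F_l'$ and $F_l$ have $\omega_i$-order at least $\omega_i(M-B_l)$ at $P_i$, and multiplicity at least $b-B_l$ at $Q_i$.

We claim that $F_l\in V(G_l;N^{(l)})$ for a divisor $G_l$, supported on the $p_i$ and the supports of $G$ and $N$, such that
\begin{equation}\label{eq:degGl}
\deg G_l=\sigma(M-B_l)+\eta_l\,(M-B_l/\lambda).
\end{equation}
For $l=0$ take $G_0=G$. Assume the claim for $l-1$ and put $G'=G_{l-1}-\beta_lN^{(l)}$. Since $\eta_l=\eta_{l-1}/\lambda$, we have
\[
\deg G'=\sigma(M-B_l)+\eta_{l-1}(M-B_l/\lambda).
\]
By Lemma \ref{lem:subst}, $F_l'\in V(G';N^{(l-1)})$. Let $d=\deg_yF_l'$ and let $f\neq0$ be the coefficient in $F'_l$ of a monomial of degree $d$. Then $f\in H^0(G'-dN^{(l-1)})$. Translating the variables $y_i$ by constants does not change $f$. So $f$ vanishes at $z(P_i)$ to order at least $\omega_i(M-B_l-d)$. Counting zeros we obtain
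\[
\sigma(M-B_l-d)\leq\deg G'-d(\sigma+\eta_{l-1}),
\]
that is, $d\leq M-B_l/\lambda$. By Lemma \ref{lem:subst} we can take $G_l=G'+j_l(M-B_l/\lambda)p_l$, which satisfies \eqref{eq:degGl}.

Finally $F_r$ is a non-zero element of $H^0(G_r)$, and $\eta_r=t\lambda$. Counting its zeros gives
\[
\sigma(M-B_r)+t(b-B_r)\leq\deg G_r=\sigma(M-B_r)+t(\lambda M-B_r).
\]
Thus $b\leq\lambda M$.
\end{proof}

\section{The effect of degenerations on linear systems}\label{sec:deg}

It remains to degenerate $H^0(X,kA)$ to a space $V(G;N)$ which satisfies the congruences \eqref{eq:congr}.

Fix $k$ and a finite list of integral multiplicities. Let $V$ be a finite-dimensional space of holomorphic functions on a connected complex manifold of dimension $n$. We call $V$ \emph{effective} if for every tuple of distinct points some non-zero element of $V$ has at least the listed multiplicities there. This is a rank condition, given by the vanishing of holomorphic minors, so it suffices to check it on a non-empty open set of tuples. For rational functions the choice of domain is therefore irrelevant. A space containing an effective space is effective.

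\begin{lemma}\label{lem:limit}
Let $F_{1,\tau},\dots,F_{h,\tau}$ be a basis of an effective space for every small $\tau\neq0$.
\begin{itemize}
\item[a)] If the $F_{i,\tau}$ converge locally uniformly to linearly independent functions as $\tau\to0$, then the limits span an effective space.
\item[b)] Assume that the $F_{i,\tau}$ are holomorphic in $\tau$ at $\tau=0$. Let $W$ be a finite-dimensional space containing the lowest non-zero $\tau$-coefficient of every non-zero combination $\sum c_i(\tau)F_{i,\tau}$ with $c_i\in\C\{\tau\}$. Then $W$ is effective.
\end{itemize}
Moreover, if $V$ is effective and $u$ is one of a system of local coordinates, then the initial terms of the elements of $V$, expanded in powers of $u$, span an effective space.
\end{lemma}

\begin{proof}
Fix a tuple of points. The matrix of the multiplicity conditions has rank less than $h$ for $\tau\neq0$. In a) this persists in the limit. In b) the matrix has a non-zero kernel vector over $\C\{\tau\}$, and every $\tau$-coefficient of the resulting function has the required multiplicities. For the last claim take a basis $F_i$ adapted to the filtration of $V$ by the order in $u$. If $F_i$ has order $\beta_i$, apply a) to $\tau^{-\beta_i}F_i(\,\cdot\,,\tau u)$.
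\end{proof}

By a \emph{cone} we mean a tuple $\cald=(D;N_1,\dots,N_r)$ of $\R$-divisors of positive degree on $\P^1$. Its \emph{degrees}, \emph{heights} and \emph{volume} are
\[
d_i=\deg N_i,\qquad h_i=\frac{\deg D}{d_i},\qquad h_1\cdots h_r\deg D .
\]
It is \emph{effective} if $V(kD;N_1,\dots,N_r)$ is. It is \emph{monomial} if all its divisors are supported at $\infty$. In that case $V(kD;N_1,\dots,N_r)$ consists of the polynomials of weighted degree at most $k\deg D$, where $z$ has weight $1$ and $y_i$ has weight $d_i$. For $\R$-divisors $G$ and $\Theta$ we write
\[
G^\Theta=G+(\deg G)\,\Theta .
\]
This is linear in $G$. The next three lemmas describe operations on cones. Each of them preserves the volume, and none of them decreases a degree.

\begin{lemma}\label{lem:move}
Let one point $p\in\C$ in the support of a cone vary, keeping all coefficients and all other points fixed. If the cone is effective for all large $|p|$, then so is the cone obtained by replacing $p$ with $\infty$.
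\end{lemma}

\begin{proof}
Write $kD-\sum\beta_iN_i=G+cp$ with $G$ independent of $p$. Then
\[
H^0(G+cp)=(1-z/p)^{-\lfloor c\rfloor}H^0(G+\lfloor c\rfloor\infty).
\]
As $p\to\infty$ this tends to a subspace of $H^0(G+c\infty)$, and Lemma \ref{lem:limit} a) applies.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $\cald$ be an effective cone with $\deg\lfloor N_l\rfloor\geq0$. Let $\rho\geq1$ and $j=(\rho-1)d_l$, and assume that $N_l(p)+j\in\Z$ for some point $p$. Put $\Theta=(\rho-1)p$. Then
\[
\big(D^\Theta;\,N_1^\Theta,\dots,(N_l+jp)^\Theta,\dots,N_r^\Theta\big)
\]
is effective. This divides $h_l$ by $\rho$, keeps the other heights, and changes coefficients only at $p$.
\end{lemma}

\begin{proof}
Take $g$ from Lemma \ref{lem:subst} for $N_l$, $p$ and $j$, and pass to initial terms in $u=y_l-g$. We can treat each monomial $\prod_{i\neq l}y_i^{\beta_i}$ separately. Its coefficient $F$ lies in $V(G;N_l)$, in the single variable $y_l$, where $G=kD-\sum_{i\neq l}\beta_iN_i$. Write $F=u^\beta F'$ with $F'|_{y_l=g}\neq0$, and let $G'=G-\beta(N_l+jp)$. Since $F'\in V(G';N_l)$, its degree in $y_l$ is at most $\kappa=\deg G'/d_l$. So the initial term $F'|_{y_l=g}\,u^\beta$ has its coefficient in $H^0(G'+j\kappa p)=H^0(G'^{\,\Theta})$, as required. The operation multiplies $d_l$ by $\rho^2$, and it multiplies $\deg D$ and the other $d_i$ by $\rho$.
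\end{proof}

\begin{lemma}\label{lem:halve}
Let $\cald$ be an effective monomial cone and let $c\leq d_l$ be a positive integer. Let $p_1,\dots,p_c\in\C$ be distinct, and let $\Theta=\sum\theta_ip_i$ with real $\theta_i>0$ and $\sum\theta_i=1$. Then
\[
\big(D^\Theta;\,N_1^\Theta,\dots,2N_l^\Theta,\dots,N_r^\Theta\big)
\]
is effective. This halves $h_l$ and keeps the other heights.
\end{lemma}

For the proof we may assume that the $\theta_i$ are rational. Indeed $\lfloor x'\rfloor\leq\lfloor x\rfloor$ for all $x'$ close to $x$, so a small change of the $\theta_i$ can only shrink the space in question. Choose positive integers $\nu_i$ such that $\theta_i$ is proportional to $1/\nu_i$, and put
\[
\Delta_\tau=\prod_{i=1}^c\big((z-p_i)^2-4\tau^{\nu_i}\big),\qquad
R_\tau=\prod_{i=1}^c(z-p_i)\Big(1-\frac{4\tau^{\nu_i}}{(z-p_i)^2}\Big)^{1/2}.
\]
Thus $R_\tau^2=\Delta_\tau$. For small $\tau\neq0$ the curve $y^2=\Delta_\tau(z)$ is irreducible. As $\tau\to0$ it breaks into two rational curves meeting over the points $p_i$. The $\tau$-coefficients of $R_\tau$ are rational functions with poles only at the $p_i$ and at $\infty$, the latter of order at most $c$. We need the following estimate, which is proved at the end of the section.

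\begin{lemma}\label{lem:nodes}
Let $S,T\in\C\{\tau\}[z]$, not both zero. Let $f$ and $f^-$ be the lowest non-zero $\tau$-coefficients of $S+TR_\tau$ and $S-TR_\tau$. If $\ord_\infty f^-\geq-\kappa$, then $\ord_{p_i}f\geq-\kappa\theta_i$ for all $i$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:halve}]
Let $z$ range over a small disc away from the $p_i$, and fix a small $\tau\neq0$. Near the hypersurface $y_l=R_\tau(z)$ we can use $u=y_l^2-\Delta_\tau$ as a coordinate in place of $y_l$. The polynomial $u$ is irreducible, and it has weighted degree $2d_l$ because $c\leq d_l$.

Consider an element $u^{\beta_l}F'(z,y_l)\prod_{i\neq l}y_i^{\beta_i}$ of $V(kD;N_1,\dots,N_r)$ with $u\nmid F'$. The weighted degree of $F'$ is at most
\[
\kappa_\beta=k\deg D-2\beta_ld_l-\sum_{i\neq l}\beta_id_i .
\]
Hence $F'(z,R_\tau)$ is a non-zero linear combination of the functions $z^a$ with $a\leq\kappa_\beta$ and $z^aR_\tau$ with $a\leq\kappa_\beta-c$. Passing to initial terms in $u$, we see that these functions, multiplied by $u^{\beta_l}\prod_{i\neq l}y_i^{\beta_i}$ for all $\beta$, form a basis of an effective space.

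Now let $S+TR_\tau$ be a non-zero combination over $\C\{\tau\}$ of the functions belonging to one $\beta$. All $\tau$-coefficients of $S\pm TR_\tau$ have a pole of order at most $\kappa_\beta$ at $\infty$. By Lemma \ref{lem:nodes} the lowest coefficient of $S+TR_\tau$ lies in $H^0(\kappa_\beta(\infty+\Theta))$. We conclude by Lemma \ref{lem:limit} b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ineq} a)]
Our list of multiplicities consists of $\lceil km\rceil$ taken $s$ times and $b$ taken $t$ times. Since the points are very general, a section with these multiplicities exists for every choice of points. A monomial cone of volume $w$ is determined by its heights, and we denote it by $\langle h_1,\dots,h_r\rangle$. Its degrees are $d_i=w/(h_i\,h_1\cdots h_r)$.

\emph{Step 1: the cone $\langle1,\dots,1\rangle$ is effective.} By Bertini's theorem, $r$ general members of $|A|$ cut out a flag of smooth irreducible subvarieties, ending with a curve of degree $w$. At a point of this curve take their local equations $y_1,\dots,y_r$ and one more coordinate $z$, and trivialize $A$. Pass to initial terms of $H^0(X,kA)$ in $y_1,\dots,y_r,z$ successively. After the first $r$ steps the coefficient of $y^\beta$ is a section of $(k-|\beta|)A$ on the curve. So we end with monomials $z^ay^\beta$ satisfying $a\leq w(k-|\beta|)$, as claimed.

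\emph{Step 2: one halving pays for $c-1$ congruences.} Suppose that $\langle h_1,\dots,h_r\rangle$ is effective and that all its degrees are at least $c$. Halve one height by Lemma \ref{lem:halve}, using $c$ points $p_i$. Each resulting $N_l$ has degree at least $2c$ and at most $c+1$ points in its support, so $\deg\lfloor N_l\rfloor\geq0$. This remains true after applying Lemma \ref{lem:lower} or Lemma \ref{lem:move}. Moreover $N_l(p_i)$ is $\theta_i$ times a constant which is at least $c$. Hence for each $i<c$ we can prescribe one of the coefficients $N_l(p_i)$ modulo $\Z$ by a choice of $\theta_i\in(0,1/c]$. The remaining weight $\theta_c=1-\sum_{i<c}\theta_i$ is positive.

We may therefore apply Lemma \ref{lem:lower} once at each of $p_1,\dots,p_{c-1}$, with any prescribed indices and factors $\rho\geq1$. Indeed the numbers $j$ involved depend only on degrees, so they are known before the $\theta_i$ and $p_i$ are chosen, and each application changes coefficients at its own point only. As the positions of the $p_i$ are arbitrary, Lemma \ref{lem:move} lets us send any of them to $\infty$ afterwards, one at a time. In particular we can halve one height, decrease $c-1$ heights at will, and obtain an effective monomial cone again.

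\emph{Step 3: it suffices to find an effective cone $\langle2h,h,\dots,h\rangle$ such that}
\begin{equation}\label{eq:goal}
h\geq m\ \text{ and }\ d_1\geq2n-1,\qquad\text{or}\qquad h=m\ \text{ and }\ d_1\geq n.
\end{equation}
Note that $d_1$ is the smallest degree. We halve the first height as in Step 2, with $c=2r+1$ in the first case and $c=r+1$ in the second. After this all the divisors $N_l$ coincide. In the first case we use $p_{r+1},\dots,p_{2r}$ to lower all heights from $h$ to $m$, and we send these points to $\infty$. The $N_l$ then agree away from $\infty$ and have the same degree, so they coincide again.

In both cases we get an effective cone $(D;N,\dots,N)$ of volume $w$ with all heights equal to $m$. It has $\deg\lfloor N\rfloor\geq0$, and $N(p_1),\dots,N(p_r)$ can be prescribed modulo $\Z$. With $\lambda=\mu/m$ we have
\[
\deg N=w/m^n=s+t\lambda^n,\qquad\deg kD=km\deg N.
\]
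We choose $\theta_1,\dots,\theta_r$ so that \eqref{eq:congr} holds. Proposition \ref{prop:bound}, with $G=kD$, $M=km$ and all $\omega_i=1$, gives $b\leq k\mu$.

\emph{Step 4: reaching \eqref{eq:goal}.} Applying Step 2 repeatedly with $c=1$ we see that $\langle1,\frac12,\dots,\frac12\rangle$ is effective. It has $d_1=2^{n-2}w$, and its other degrees are $2d_1$. So it satisfies the first condition in \eqref{eq:goal}, unless $(n,w)$ is one of
\[
(2,2),\quad(3,1),\quad(3,2),\quad(4,1),\quad(5,1).
\]

In the first four cases $m\leq1/3$. We divide $h_1,\dots,h_r$ in turn by $\rho=3/2$, using Lemma \ref{lem:lower} at a point of $\C$ which is then sent to $\infty$. This is allowed because the successive values of $j$ are integers:
\[
\begin{array}{c|cccc}
(n,w)&(2,2)&(3,1)&(3,2)&(4,1)\\ \hline
\text{values of }j&1&1,\,3&2,\,6&2,\,6,\,9\\
\text{final }d_1&9/2&27/4&27/2&81/4
\end{array}
\]
We arrive at $\langle\frac23,\frac13,\dots,\frac13\rangle$, and $d_1\geq2n-1$ in each case.

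For $(n,w)=(5,1)$ we have $m\leq 1/2$. We use Step 2 with $c=1$, $2$ and $4$:
\[
\langle1,1,1,1\rangle\ \longrightarrow\ \langle1,1,1,\tfrac12\rangle\ \longrightarrow\ \langle1,1,\tfrac12,m\rangle\ \longrightarrow\ \langle2m,m,m,m\rangle .
\]
The heights halved are $h_4$, $h_3$ and $h_2$, in this order. The smallest degrees of the first three cones are $1$, $2$ and $2/m\geq4$, as required. The last cone has $d_1=1/(4m^5)\geq8$, so it satisfies the second condition in \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ineq} b)]
The space of polynomials in $z,y$ of degree at most $k$ is effective for the given multiplicities, rounded up. Let $\Theta=\theta_1p_1+\theta_2p_2$ be as in Lemma \ref{lem:halve} with $c=2$, and put $D=\infty+2\Theta$. We claim that the cone $(D;3D)$ is effective.

As before we may assume that the $\theta_i$ are rational. For small $\tau\neq0$ the polynomial
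\[
u=(y+R_0)^2-\Delta_\tau=y^2+2yR_0+(\Delta_0-\Delta_\tau)
\]
is an irreducible cubic. We take initial terms in $u$ along the branch $y=R_\tau-R_0$. They have the form $F'(z,R_\tau-R_0)\,u^\beta$ with $\deg F'\leq\kappa=k-3\beta$. For each $\beta$ choose monomials $F'$ of degree at most $\kappa$ whose restrictions to the branch form a basis of the span of all such restrictions over the fraction field of $\C\{\tau\}$. They give a basis for every small $\tau\neq0$ as well.

Let $F'$ be a non-zero combination of these monomials over $\C\{\tau\}$. The $\tau$-coefficients of $R_\tau-R_0$ are regular at $\infty$, and those of $-R_\tau-R_0$ have at most double poles there. So the lowest coefficients $f$ of $F'(z,R_\tau-R_0)$ and $f^-$ of $F'(z,-R_\tau-R_0)$ satisfy $\ord_\infty f\geq-\kappa$ and $\ord_\infty f^-\geq-2\kappa$. By Lemma \ref{lem:nodes} we get $f\in H^0(\kappa D)$. The claim follows from Lemma \ref{lem:limit} b).

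Put $M=k/3$ and $a=\lceil M/q\rceil$. We now use a standard collision, compare \cite[\S2]{Tev}. Place the $q$ points of multiplicity $a$ at $(z_0,c_1),\dots,(z_0,c_q)$. If $F=\sum(z-z_0)^iF_i(y)$ has these multiplicities, then $\prod_l(y-c_l)^{a-i}$ divides $F_i$ for $i<a$. Let all $c_l$ tend to $c_0$, keeping the other points fixed, and take a limit of the functions $F$ in the projective space of $V(kD;3D)$. In the limit $(y-c_0)^{q(a-i)}$ divides $F_i$. Thus the $\frac1q$-order of $F$ at $(z_0,c_0)$ is at least $M/q$.

We apply Proposition \ref{prop:bound} with $G=kD$, $N=3D$, $t=1$, $\lambda=\sqrt{1-1/q}$, $\omega_1=\dots=\omega_8=1$ and $\omega_9=1/q$. We have $\deg N=9=\sigma+\lambda^2$, $\deg G=9M$ and $\deg\lfloor N\rfloor\geq3$. Since $N(p_1)=6\theta_1$, condition \eqref{eq:congr} holds for $\theta_1=(1-\lambda+\lambda^2)/6$. Hence $b\leq\lambda k/3$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:nodes}]
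Both $S+TR_\tau$ and $S-TR_\tau$ are non-zero, because $\Delta_\tau$ is not a square. Let $v$ and $v^-$ be their orders in $\tau$. Fix $i$ and write $p=p_i$, $\nu=\nu_i$. On a small annulus around $p$, and for small $\tau$, define $\xi$ and $\xi'$ by
\[
\xi+\xi'=z-p,\qquad\xi\xi'=\tau^\nu,\qquad\xi\equiv z-p\pmod\tau .
\]
Then $R_\tau$ is $\xi-\xi'$ times a function holomorphic near $(z,\tau)=(p,0)$. So there is a convergent power series $\Psi$ with $S+TR_\tau=\Psi(\xi,\xi',\tau)$ and $S-TR_\tau=\Psi(\xi',\xi,\tau)$. Substituting $\xi'=\tau^\nu/\xi$ we obtain Laurent expansions
\[
S+TR_\tau=\sum_{l\in\Z}g_l(\tau)\,\xi^l,\qquad S-TR_\tau=\sum_{l\in\Z}g_l(\tau)\,\tau^{\nu l}\xi^{-l}.
\]
Therefore $v=\min_l\ord_\tau g_l$ and $v^-=\min_l(\ord_\tau g_l+\nu l)$. The first minimum is attained at $l=\ord_pf$, and the second at $l=-\ord_pf^-$. Inserting each of these indices into the other minimum gives
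\[
v^-\leq v+\nu\ord_pf,\qquad v\leq v^-+\nu\ord_pf^- .
\]
With $\varphi=v-v^-$, which does not depend on $i$, this reads
\[
\ord_{p_i}f\geq-\varphi/\nu_i,\qquad\ord_{p_i}f^-\geq\varphi/\nu_i .
\]
The function $f^-$ is regular away from the $p_i$ and $\infty$, so $\varphi\sum1/\nu_i\leq\sum\ord_{p_i}f^-\leq\kappa$. Hence $\varphi/\nu_i\leq\kappa\theta_i$, which proves the Lemma.
\end{proof}

The cases left open by Theorem \ref{thm:main} and Corollary \ref{cor:homog} are $8\leq s\leq26$ points in $\P^3$ and $16\leq s\leq80$ points in $\P^4$. In $\P^4$ our argument needs six congruences, while halvings with $c=1,2,4$ provide only four. A natural next problem is to decide whether Corollary \ref{cor:homog} holds for sixteen points in $\P^4$.

\end{document}
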